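# Pieri tensors of border rank at least 3ℓ − o(ℓ), and explicit tensors of rank greater than 3n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gondi constructed GL(V)-invariant Pieri tensors of border rank at least (2 − o(1))ℓ, where ℓ is the largest of the three dimensions. We raise this to 3ℓ − O(ℓ^{5/6}), with dim V = 3. Without the invariance requirement, we construct explicit a × b × c tensors of border rank at least a + b + c − O(ℓ^{2/3}) in a wide range of formats. This improves Lovitz's record 3n − 11n^{3/4} for cubic formats. Finally, we construct explicit n × n × n tensors of rank at least (49/16 − o(1))n over ℂ, which breaks the 3n barrier for tensor rank.

## 1. Introduction

All tensors are complex. We write $R$ for rank and $\underline R$ for border rank. A family of tensors is *explicit* if its entries are integers that can be written in binary in time polynomial in the dimensions. This is the notion used in [LM2, Lo].

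If $\mu/\lambda$ is a horizontal strip of $d$ boxes, there is an equivariant map $\mathrm{Sym}^dV\otimes \mathbf S_\lambda V\to \mathbf S_\mu V$, nonzero and unique up to scale. We call it the *Pieri tensor* $T_{\lambda\mu}$. Up to exchanging $V$ and $V^*$, this is the tensor defined in [G, §3].

### Previous results

* **Invariant tensors.** Building on Wu [W], Gondi [G] found Pieri tensors with three different dimensions and border rank at least $(2-o(1))\ell$. He also showed that his flattenings cannot reach $2\ell$ when $d=1$.
* **Border rank of explicit tensors.** Landsberg and Michałek [LM2] obtained $2.02n$ in format $n\times n\times n$. The best bound I know of is $3n-11n^{3/4}$, due to Lovitz [Lo].
* **Rank of explicit tensors.** The best bound I know of over $\mathbb C$ is $3n-O(\log n)$, due to Alexeev, Forbes and Tsimerman [AFT].

Lovitz asks for explicit tensors of border rank, "or even, tensor rank", greater than $3n$. He also asks for extensions to non-square formats [Lo, Questions 1 and 3].

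### New results

**Theorem A.** Let $\dim V=3$ and let $k$ be large. Put $\ell=(k+1)(k+2)(2k+3)/2$, and let $d$ be the largest integer with $\binom{d+2}2<\ell$. Put
$$\lambda=(2k+1,\,k+1,\,0),\qquad \mu=(d+k,\,k+1,\,k+1).$$
The three dimensions of $T_{\lambda\mu}$ are $\ell>\binom{d+2}2>\binom{d+1}2$, and
$$\underline R(T_{\lambda\mu})\ge 3\ell-O(\ell^{5/6}).$$

**Theorem B.** Let $a\le b\le c$ and $m=\lceil (bc)^{1/3}\rceil$, and suppose $a\ge 2m$. There is an explicit $a\times b\times c$ tensor of border rank at least
$$a+b+c-40m.$$
In particular, there are explicit $n\times n\times n$ tensors of border rank at least $3n-40\lceil n^{2/3}\rceil$.

**Theorem C.** There are explicit $n\times n\times n$ tensors $T_n$ with
$$R(T_n)\ge\left(3+\frac1{16}-O\left(\sqrt{\frac{\log\log n}{\log n}}\right)\right)n.$$

Theorem A improves the constant in Gondi's main result from 2 to 3. Theorem B improves the error exponent in Lovitz's bound and covers unbalanced formats. Theorem C answers the tensor rank part of his first question. Its proof uses an exact decomposition, and I do not prove a border rank bound above $3n$.

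Theorems A and B follow the strategy of [LM2, Lo], which combines border substitution with Koszul flattenings. Theorem C rests on a new inequality, Proposition 9. It measures the slack in the Koszul bound using Clifford modules chosen according to the decomposition.

## 2. Two tools

We view an $a\times b\times c$ tensor as a linear map $T:U\to\mathrm{Mat}_{c\times b}$ with $\dim U=a$. Its values are its *slices*. The first tool is the border substitution method [BL, LM1].

**Lemma 1.** Let $T$ be injective and $0\le w\le a$. There is a $w$-dimensional subspace $W\subseteq U$ with
$$\underline R(T)\ge a-w+\underline R(T|_W).$$
If a connected solvable algebraic group acts on the three factors and preserves $T$, then $W$ can be chosen stable under it.

*Proof.* Write $T=\lim T_j$ with $R(T_j)\le r=\underline R(T)$. For large $j$, the map $T_j$ is injective, so the first factors in a decomposition of $T_j$ span $U^*$. Let $W_j$ be the common kernel of $a-w$ independent ones. Then $R(T_j|_{W_j})\le r-a+w$, and any limit point $W$ of the $W_j$ in the Grassmannian works. The set of subspaces that work is Zariski closed and stable under the group. Borel's fixed point theorem gives the last claim. ∎

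The second tool is the Koszul flattening [LO]. Fix $s,t\ge1$ and put $e=s+t-1$. Let $\theta_0,\dots,\theta_{e-1}$ be a basis of $\mathbb F^e$, where $\mathbb F$ is a field. For $c\times b$ matrices $X_0,\dots,X_{e-1}$, define
$$K(X)=\sum_h(\theta_h\wedge\cdot)\otimes X_h:\ \Lambda^{t-1}\mathbb F^e\otimes\mathbb F^b\longrightarrow\Lambda^{t}\mathbb F^e\otimes\mathbb F^c .$$
For a space $\mathcal W$ of complex matrices, put
$$\kappa_{s,t}(\mathcal W)=\binom{e-1}{t-1}^{-1}\max_{X\in\mathcal W^e}\operatorname{rk}K(X).$$
If $\sum_h\theta_h\otimes X_h$ has rank one, then $K(X)$ has rank $\binom{e-1}{t-1}$. Subadditivity and semicontinuity of matrix rank therefore give
$$\underline R(T)\ge\kappa_{s,t}(T(U)).\tag{1}$$
For $t\times s$ matrices, $K(X)$ is square of size $s\binom e{t-1}=t\binom et=e\binom{e-1}{t-1}$.

We need a weighted version of the Toeplitz examples in [LO, DM]. Index rows and columns from 0.

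**Lemma 2.** Over any field, suppose that each $X_h$ is a $t\times s$ matrix whose $(i,j)$ entry is nonzero exactly when $i+j=h$. Then $K(X)$ is invertible.

*Proof.* The columns of $K(X)$ are indexed by pairs $(I,j)$ with $|I|=t-1$ and $0\le j<s$. The rows are indexed by pairs $(J,i)$ with $|J|=t$ and $0\le i<t$. Column $(I,j)$ is nonzero exactly in the rows $(I\cup\{h\},h-j)$ with $h\notin I$ and $0\le h-j<t$.

Give row $(J,i)$ the weight $i^2/2-\sum\max(x,y)$, where the sum is over two-element subsets $\{x,y\}\subseteq J$. Fix a column $(I,j)$. Up to a constant, the weight of $(I\cup\{h\},h-j)$ is
$$g(h)=\tfrac12(h-j)^2-\sum_{x\in I}\max(h,x).$$
For all integers $h\ge0$,
$$g(h+1)-g(h)=\bigl|\{0,\dots,h\}\setminus I\bigr|-j-\tfrac12.$$
So $g$ has a unique minimum, at the $(j+1)$-st smallest element $h^*$ of $\{0,\dots,e-1\}\setminus I$.

The number $i^*=h^*-j$ counts the elements of $I$ below $h^*$, so $0\le i^*<t$. Thus $(I\cup\{h^*\},i^*)$ is the unique row of least weight in which this column is nonzero. This row determines the column, because $h^*$ is the $(i^*+1)$-st smallest element of $I\cup\{h^*\}$.

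After the rows are ordered by weight, the columns therefore have their first nonzero entries in distinct rows. Hence they are independent. ∎

## 3. Proof of Theorem A

### The tensor as a space of differential operators

Let $x_1,x_2,x_3$ be a basis of $V$, with dual basis $\partial_1,\partial_2,\partial_3$. Let
$$U\subseteq\mathrm{Sym}^kV\otimes\mathrm{Sym}^{k+1}V^*$$
be the irreducible module with highest weight vector $v=x_1^k\partial_3^{k+1}$. Its elements act on polynomials as differential operators. This gives an equivariant map
$$T:U\to\mathrm{Hom}(\mathrm{Sym}^dV,\mathrm{Sym}^{d-1}V).$$
Since $d\ge k+1$, this map is nonzero, and hence injective.

Twisting $U$ and $\mathrm{Sym}^{d-1}V$ by $\det^{k+1}$ turns them into $\mathbf S_\lambda V$ and $\mathbf S_\mu V$. So $T=T_{\lambda\mu}$.

The irreducible $\mathfrak{sl}_3$-module with highest weight $(i,j)$, in the basis of fundamental weights, has dimension
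$$D(i,j)=(i+1)(j+1)(i+j+2)/2.$$
Thus $\dim U=D(k,k+1)=\ell$.

**Lemma 3.** Let $1\le p\le k$. Every subspace $W\subseteq U$ that is stable under the upper triangular Borel subgroup and has dimension at least $p(k+2)^2$ contains the $2p-1$ operators
$$x_1^{k-i}x_2^i\partial_3^{k+1}\quad(0\le i<p),\qquad x_1^k\partial_2^i\partial_3^{k+1-i}\quad(1\le i<p).\tag{2}$$

*Proof.* Let $E_1,E_2$ be the simple raising operators and $F_1,F_2$ the simple lowering operators. Let $\mathcal U$ be the enveloping algebra of the Lie algebra generated by $E_1,E_2$. The standard presentation of irreducible modules [H, §21.4] gives
$$\dim\ \mathcal U/(\mathcal UE_1^{i+1}+\mathcal UE_2^{j+1})=D(i,j).$$

Up to nonzero scalars, the operators (2) are $F_1^iv$ and $F_2^iv$. Each spans its weight space in $U$. The nonzero Borel-stable space $W$ contains $v$.

Suppose $F_1^iv\notin W$ for some $1\le i<p$. The module $U^*$ is generated over $\mathcal U$ by its lowest weight vector $v^*$, and $E_2^{k+2}v^*=0$. The space $W$ is spanned by weight vectors and has none of the weight of $F_1^iv$. Hence $E_1^iv^*$ vanishes on $W$.

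It follows that $W^*$ is a quotient of $\mathcal U/(\mathcal UE_1^i+\mathcal UE_2^{k+2})$. Therefore
$$\dim W\le D(i-1,k+1)<p(k+2)^2,$$
a contradiction. In the same way, $F_2^iv\notin W$ would give $\dim W\le D(k,i-1)<p(k+2)^2$. ∎

**Lemma 4.** Let $p\le k$ be prime. The span $\mathcal W$ of the operators (2) satisfies
$$\kappa_{p,p}(\mathcal W)\ge\Bigl(2-\frac1p\Bigr)\binom{d-k+1}2.$$

*Proof.* Use the bases $x_1^\alpha x_2^\beta x_3^\gamma/\gamma!$ in the source and the target. Keep only the $\binom{d-k+1}2$ source vectors with $\gamma\ge k+1$, and label them $y^\beta z^{\gamma-k-1}$. Label the target vectors $y^\beta z^\gamma$. With these labels, the operators (2) become
$$y^i\quad(0\le i<p),\qquad z^i\partial_y^i\quad(1\le i<p).$$
We claim that their Koszul flattening is injective on $\Lambda^{p-1}\mathbb C^{2p-1}\otimes\mathbb C[y,z]$. Its matrix has integer entries, so it suffices to prove this modulo $p$.

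Modulo $p$, the operators are linear over the domain $\mathbb F_p[y^p,z]$. The ring $\mathbb F_p[y,z]$ is free over this domain, with basis $1,y,\dots,y^{p-1}$. So the flattening is a square matrix over $\mathbb F_p[y^p,z]$.

Specialize $y^p=0$ and $z=1$. Then $y^i$ has its nonzero entries exactly on the $i$-th subdiagonal. The operator $\partial_y^i$ has its nonzero entries exactly on the $i$-th superdiagonal, since $j!/(j-i)!\ne0$ in $\mathbb F_p$ for $i\le j<p$. After we reverse the columns and reorder the operators, Lemma 2 applies. The determinant is therefore nonzero, which proves the claim.

The lemma follows because $\binom{2p-1}{p-1}/\binom{2p-2}{p-1}=2-1/p$. ∎

Choose a prime $p$ with $\sqrt k\le p\le2\sqrt k$. Apply Lemma 1 with the Borel subgroup and $w=p(k+2)^2$. By Lemmas 3 and 4 and inequality (1),
$$\underline R(T_{\lambda\mu})\ge\ell-p(k+2)^2+\Bigl(2-\frac1p\Bigr)\binom{d-k+1}2.$$
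Here $\ell\sim k^3$, $d=O(k^{3/2})$ and $\binom{d-k+1}2=\ell-O(kd)$. The right side is thus $3\ell-O(k^{5/2})=3\ell-O(\ell^{5/6})$. This proves Theorem A. ∎

## 4. Proof of Theorem B

We first show that the Koszul bound for a full matrix space survives the imposition of a few linear conditions. The degeneration to a Young diagram follows an idea in [LM1].

**Lemma 5.** If $\mathcal W\subseteq\mathrm{Mat}_{2t\times2s}$ has codimension $\delta$, then
$$\kappa_{s,t}(\mathcal W)\ge(s+t-1)\Bigl(2-\frac{2\delta}{st}\Bigr).$$

*Proof.* The function $\kappa_{s,t}$ is invariant under $GL_{2t}\times GL_{2s}$ and lower semicontinuous on the Grassmannian. Apply Borel's fixed point theorem to the orbit closure of $\mathcal W$. We may then assume that $\mathcal W$ is stable under lower triangular matrices on the left and upper triangular matrices on the right. Such a space is spanned by matrix units. Its $\delta$ missing positions form a Young diagram in the top left corner.

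Divide the matrix into four $t\times s$ blocks. Place a tuple as in Lemma 2 in both the top right and the bottom left block, and put zero in the other two. Each of the two blocks contributes $e=s+t-1$ to the normalized rank.

A row of the top right block that meets the diagram lies in a row with more than $s$ missing positions. So there are at most $\delta/s$ such rows. Setting each of them to zero costs at most $e/t$. Likewise, at most $\delta/t$ columns of the bottom left block meet the diagram, and setting each to zero costs at most $e/s$. The resulting tuple lies in $\mathcal W$. ∎

For positive integers $a,m,s,t$, define
$$J_{a,m,s,t}:\mathbb C[x]_{<a}\to\mathrm{Mat}_{2tm\times2sm},\qquad f\mapsto\operatorname{diag}\bigl(J_1(f),\dots,J_m(f)\bigr).$$
Here $J_i(f)$ is the $2t\times2s$ matrix that lists, row by row, the first $4st$ Taylor coefficients of $f$ at $x=i$. In the monomial basis, the nonzero entries have the form $\binom jh i^{j-h}$. So this tensor is explicit.

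The next proof uses the Wronskian argument behind the subspace designs of Guruswami and Kopparty [GK].

**Proposition 6.** For every $W\subseteq\mathbb C[x]_{<a}$ with $\dim W\ge8st$,
$$\kappa_{s,t}\bigl(J_{a,m,s,t}(W)\bigr)\ge(s+t-1)\Bigl(2m-\frac{4a}{st}\Bigr).$$

*Proof.* Put $h=4st$. We may assume $\dim W=2h$. Let $\delta_i$ be the codimension of $J_i(W)$ in $\mathrm{Mat}_{2t\times 2s}$.

Let $\nu_0<\dots<\nu_{2h-1}$ be the orders of vanishing at $i$ of the nonzero elements of $W$. Exactly $h-\delta_i$ of them are less than $h$. Hence $\nu_j\ge j+\delta_i$ for all $j\ge h-\delta_i$. The Wronskian of a basis of $W$ therefore vanishes at $i$ to order at least
$$\sum_j(\nu_j-j)\ge h\delta_i.$$
The Wronskian is a nonzero polynomial of degree at most $2ha$, so $\sum_i\delta_i\le2a$.

A general tuple in $W^{s+t-1}$ attains the maximal Koszul rank in all $m$ blocks simultaneously. Summing the bound of Lemma 5 over the blocks gives the result. ∎

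To prove Theorem B, put $s=\lfloor b/(2m)\rfloor$ and $t=\lfloor c/(2m)\rfloor$. Then
$$1\le s\le t,\qquad a\le b\le4ms,\qquad 8st\le 2bc/m^2\le2m\le a.$$
Let $T$ be $J_{a,m,s,t}$, padded with zero rows and columns to size $c\times b$. It is injective, because a nonzero polynomial of degree less than $a\le4stm$ cannot vanish to order $4st$ at $m$ points.

Apply Lemma 1 with $w=8st$, followed by (1) and Proposition 6. This gives
$$\underline R(T)\ge(a-8st)+2m(s+t-1)-\frac{8a}s\ge(a-2m)+(b+c-6m)-32m.$$
This proves Theorem B. ∎

## 5. Proof of Theorem C

In this section we regard a tensor as a matrix $X$ with entries in a vector space $A$, and we multiply entries in the exterior algebra $\Lambda=\Lambda A$. If $X=\sum_i\theta_iX_i$ for a basis $(\theta_i)$ of $A$, then
$$X^2=\sum_{i<j}\theta_i\theta_j\,[X_i,X_j].\tag{3}$$
The use of commutators of slices goes back to Strassen [S].

We will choose $N\times N$ slices that nearly satisfy the Heisenberg relations. The Koszul argument then gives rank at least about $2N$. We show that a decomposition of about this length must have a special property: the Poisson bracket of any two quadrics through its first factors vanishes at almost all of those factors. We then add $o(N)$ slices that make this impossible.

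### 5.1 Ranks over the exterior algebra

Let $E$ be an $r\times r$ matrix over $\Lambda$, and let $M$ be a nonzero finite-dimensional left $\Lambda$-module. Put
$$\rho_M(E)=\frac{\operatorname{rk}(E:M^r\to M^r)}{\dim M},\qquad\rho=\rho_\Lambda .$$
Every nonzero $\alpha\in A$ has $\rho(\alpha)=1/2$.

**Lemma 7.** If all entries of $E$ are homogeneous of the same degree, then $\rho_M(E)\le\rho(E)$.

*Proof.* Let $\epsilon$ be the parity operator on $\Lambda$. For $\tau\in\mathbb C$, let $v\in A$ act on $\Lambda\otimes M$ by
$$\tau\,(v\wedge\cdot)\otimes1+\epsilon\otimes v.$$
This operator has square zero, so it defines a $\Lambda$-module $M_\tau$. On $M_0$, the matrix $E$ acts as a power of $\epsilon$ tensored with its action on $M$. Thus $\rho_{M_0}(E)=\rho_M(E)$.

For $\tau\ne0$, induction on $j$ shows that the submodule generated by $1\otimes M$ contains $\Lambda^jA\otimes M$. So $M_\tau$ is generated by $\dim M$ elements, and it is free by a dimension count. Hence $\rho_{M_\tau}(E)=\rho(E)$. Semicontinuity of rank as $\tau\to0$ finishes the proof. ∎

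Fix linearly independent $u_1,v_1,\dots,u_k,v_k\in A$, and put $\omega=\sum_ju_jv_j$. This element is central in $\Lambda$.

**Lemma 8.** $\rho(\omega)\ge1-2/\sqrt k$.

*Proof.* The algebra $\Lambda$ is free over the subalgebra generated by the $u_j$ and $v_j$, so we may assume $\dim A=2k$. By the Lefschetz theorem for a symplectic vector space, $\omega:\Lambda^jA\to\Lambda^{j+2}A$ is injective for $j\le k-1$ and surjective for $j\ge k-1$. Its kernel on $\Lambda$ therefore has dimension
$$\binom{2k}k+\binom{2k}{k+1}\le\frac{2\cdot4^k}{\sqrt k}.\qquad ∎$$

### 5.2 The main inequality

For quadratic forms $q_1,q_2$ on $A$, define
$$\{q_1,q_2\}=\sum_{j=1}^k\bigl(\partial_{u_j}q_1\,\partial_{v_j}q_2-\partial_{v_j}q_1\,\partial_{u_j}q_2\bigr),$$
where $\partial_w$ is the derivative in the direction $w\in A$.

**Proposition 9.** Let $X$ be an $N\times N$ matrix with entries in $A$. Suppose that $X^2b=\omega b$ for all $b$ in a subspace $B_0\subseteq\mathbb C^N$. Let
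$$X=\sum_{i=1}^r\alpha_i\,c_ib_i^{\mathsf T},\qquad 0\ne\alpha_i\in A,\quad b_i,c_i\in\mathbb C^N,$$
be a decomposition. Let $q_1,q_2$ be quadratic forms that vanish at every $\alpha_i$. Then
$$r\ge2\rho(\omega)\dim B_0+\frac g{16},\qquad\text{where } g=\#\{i:\{q_1,q_2\}(\alpha_i)\ne0\}.$$

*Proof.* Write $X=PZQ$, where $Z=\operatorname{diag}(\alpha_1,\dots,\alpha_r)$, the matrix $P$ has columns $c_i$, and $Q$ has rows $b_i^{\mathsf T}$. Consider the $r\times r$ matrix of 3-forms
$$E=(\omega I-ZQXP)\,Z.$$
Its entries are
$$E_{ij}=\delta_{ij}\,\omega\alpha_i-\alpha_i\,y_{ij}\,\alpha_j,\qquad y_{ij}=(QXP)_{ij}\in A.\tag{4}$$
We bound $\rho(E)$ from above and from below.

*Step 1: the upper bound.* Let $\psi\in B_0\otimes\Lambda$, viewed as a column vector over $\Lambda$. Then
$$XP\,(ZQ\psi)=X^2\psi=\omega\psi .$$
This has two consequences. First, the subspace $ZQ(B_0\otimes\Lambda)$ of the image of $Z$ has dimension at least $\dim B_0\cdot\dim(\omega\Lambda)$. Second, since $\omega$ is central, this subspace is killed by $\omega I-ZQXP$. As $\rho(Z)=r/2$, we obtain
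$$\rho(E)\le\frac r2-\rho(\omega)\dim B_0.\tag{5}$$

*Step 2: a test module.* A quadratic form $q$ on $A$, possibly degenerate, has a Clifford representation on the vector space $S=\Lambda A$. If $\beta$ is the symmetric bilinear form with $\beta(v,v)=q(v)$, it is given by
$$\gamma^q(v)=(v\wedge\cdot)+\iota_{\beta(v,\cdot)},$$
where $\iota$ denotes contraction. It satisfies
$$\gamma^q(v)^2=q(v)I,\qquad\gamma^q(v)\gamma^q(w)+\gamma^q(w)\gamma^q(v)=\partial_wq(v)\,I.\tag{6}$$
In particular, if $q(\alpha)=0$, then
$$\gamma^q(\alpha)\gamma^q(w)\gamma^q(\alpha)=\partial_wq(\alpha)\,\gamma^q(\alpha).\tag{7}$$

Choose $\xi\in A^*$ that is nonzero at every $\alpha_i$. On the ordinary tensor product $H=S\otimes S$, put
$$\gamma_1(v)=\gamma^{q_1}(v)\otimes I,\qquad\gamma_2(v)=I\otimes\gamma^{q_2}(v),\qquad\gamma_3(v)=\xi(v)I.$$
Operators with different subscripts commute.

Let $M=\Lambda(\eta_1,\eta_2,\eta_3)\otimes H$, where the first factor is the 8-dimensional exterior algebra on three new generators. Let $v\in A$ act on $M$ by $\sum_{c=1}^3\eta_c\otimes\gamma_c(v)$. The square of this operator is
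$$\sum_{c<c'}\eta_c\eta_{c'}\otimes[\gamma_c(v),\gamma_{c'}(v)]=0.$$
So $M$ is a $\Lambda$-module of dimension $8\dim H$.

A 3-form $\phi$ acts on $M$ as $\eta_1\eta_2\eta_3\otimes\Phi(\phi)$, where
$$\Phi(w_1w_2w_3)=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,\gamma_{\sigma(1)}(w_1)\,\gamma_{\sigma(2)}(w_2)\,\gamma_{\sigma(3)}(w_3).$$
Multiplication by $\eta_1\eta_2\eta_3$ has rank one. Hence the rank of $E$ on $M^r$ equals the rank of the block matrix $(\Phi(E_{ij}))$ on $H^r$.

*Step 3: the lower bound.* Put $G_i=\gamma_1(\alpha_i)\gamma_2(\alpha_i)$. Since $q_1(\alpha_i)=q_2(\alpha_i)=0$,
$$G_i\gamma_c(\alpha_i)=\gamma_c(\alpha_i)G_i=0\qquad(c=1,2).\tag{8}$$
For each $\sigma\in S_3$, at least one of $\sigma(1)$ and $\sigma(3)$ lies in $\{1,2\}$. So (8) gives
$$G_i\,\Phi(\alpha_iy_{ij}\alpha_j)\,G_j=0\qquad\text{for all }i,j.$$
In $\Phi(u_lv_l\alpha_i)G_i$, only the two terms with $\sigma(3)=3$ survive, again by (8). Using (7), we get
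$$\begin{aligned}G_i\,\Phi(\omega\alpha_i)\,G_i&=\xi(\alpha_i)\sum_lG_i\bigl(\gamma_1(u_l)\gamma_2(v_l)-\gamma_2(u_l)\gamma_1(v_l)\bigr)G_i\\&=\xi(\alpha_i)\,\{q_1,q_2\}(\alpha_i)\,G_i.\end{aligned}$$
Now multiply $(\Phi(E_{ij}))$ on both sides by $\operatorname{diag}(G_1,\dots,G_r)$. By (4), the result is block diagonal, with blocks $\xi(\alpha_i)\{q_1,q_2\}(\alpha_i)G_i$.

Suppose $\{q_1,q_2\}(\alpha_i)\ne0$. For each $c\in\{1,2\}$ there is then a $w$ with $\partial_wq_c(\alpha_i)\ne0$. By (6), the anticommutator of $\gamma^{q_c}(\alpha_i)$ and $\gamma^{q_c}(w)$ is invertible. Hence $\gamma^{q_c}(\alpha_i)$ has rank at least $\frac12\dim S$, and $G_i$ has rank at least $\frac14\dim H$.

There are $g$ such indices $i$, so Lemma 7 gives
$$\rho(E)\ge\rho_M(E)\ge\frac{g\cdot\frac14\dim H}{8\dim H}=\frac g{32}.$$
Together with (5), this proves the proposition. ∎

### 5.3 Forcing nonzero brackets

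Let $k\ge4$. Let $\mathcal F$ be the span of the monomials in $z_1,\dots,z_k$ with all exponents less than $k^2$. Its dimension is $F=k^{2k}$. On $\mathcal F$, let $D_j=\partial/\partial z_j$. Let $L_j$ be multiplication by $z_j$, with monomials outside $\mathcal F$ replaced by zero.

Let $J:Y\to\mathrm{Mat}_{h\times h}$ be any linear map, and put $N=2Fh$. Define a tensor $X=X(k,J)$ of format $(2k+\dim Y)\times N\times N$ by the following slices on $\mathcal F\otimes\mathbb C^{2h}$:
$$D_j\otimes I,\quad L_j\otimes I\quad(1\le j\le k),\qquad I_{\mathcal F}\otimes\begin{pmatrix}0&J(f)\\0&0\end{pmatrix}\quad(f\in Y).$$
Its entries lie in $A=\mathbb C^{2k}\oplus Y^*$. Let $u_j$ and $v_j$ be the basis vectors of $\mathbb C^{2k}$ attached to $D_j$ and $L_j$, respectively.

**Proposition 10.** Let $r=R(X)$. There is a subspace $W\subseteq Y$ of codimension at most $r/k$ such that
$$r\ge2\Bigl(1-\frac2{\sqrt k}\Bigr)\Bigl(1-\frac1k\Bigr)N+\frac1{16}\,R\bigl(I_{\mathcal F}\otimes J|_W\bigr).$$
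Here $I_{\mathcal F}\otimes J|_W$ is the tensor $f\mapsto I_{\mathcal F}\otimes J(f)$ on $W$.

*Proof.* The slices coming from $Y$ have pairwise products zero, and they commute with the other slices. Operators in different variables $z_j$ also commute. So (3) gives
$$X^2=\sum_ju_jv_j\,[D_j,L_j]\otimes I.$$
Each $[D_j,L_j]$ is the identity on the span $\mathcal F_0$ of the monomials with all exponents at most $k^2-2$. Thus $X^2=\omega$ on $B_0=\mathcal F_0\otimes\mathbb C^{2h}$, and
$$\dim B_0=(1-k^{-2})^kN\ge(1-1/k)N.$$

Take a decomposition of $X$ of length $r$. Write its first factors as $\alpha_i=(p_i,\varphi_i)\in\mathbb C^{2k}\oplus Y^*$. For $\mathbf f=(f_1,\dots,f_{2k})\in Y^{2k}$ and $\varphi\in Y^*$, put $\varphi(\mathbf f)=(\varphi(f_1),\dots,\varphi(f_{2k}))\in\mathbb C^{2k}$. Define a quadratic form on $A$ by
$$q_{\mathbf f}(p,\varphi)=p^{\mathsf T}\varphi(\mathbf f).$$
The subspace
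$$\mathcal I=\{\mathbf f\in Y^{2k}:q_{\mathbf f}(\alpha_i)=0\text{ for all }i\}$$
has codimension at most $r$. If $\Omega$ is the standard symplectic form on $\mathbb C^{2k}$, then
$$\{q_{\mathbf f},q_{\mathbf f'}\}(\alpha_i)=\Omega\bigl(\varphi_i(\mathbf f),\varphi_i(\mathbf f')\bigr).$$

Call $i$ *bad* if $\varphi_i(\mathcal I)\subseteq\mathbb C^{2k}$ is isotropic for $\Omega$, and *good* otherwise. For a general pair $\mathbf f,\mathbf f'\in\mathcal I$, the bracket is nonzero at $\alpha_i$ for every good $i$.

Suppose that $i_1,\dots,i_e$ are bad and that $\varphi_{i_1},\dots,\varphi_{i_e}$ are linearly independent. Then the map
$$Y^{2k}\to(\mathbb C^{2k})^e,\qquad\mathbf f\mapsto\bigl(\varphi_{i_1}(\mathbf f),\dots,\varphi_{i_e}(\mathbf f)\bigr)$$
is surjective. It sends $\mathcal I$ into a product of isotropic subspaces, which has codimension at least $ke$. Hence $ke\le r$.

Consequently $W=\bigcap_{i\text{ bad}}\ker\varphi_i$ has codimension at most $r/k$ in $Y$. When we restrict $X$ to the slices indexed by $W$, all bad terms of the decomposition vanish. So there are at least $R(I_{\mathcal F}\otimes J|_W)$ good indices. Proposition 9 and Lemma 8 now give the result. ∎

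### 5.4 The explicit tensor

For large $n$, let $k$ be the largest integer with $F=k^{2k}\le n^{1/4}$. Then $k=\Theta(\log n/\log\log n)$. Put
$$s=\lfloor n^{1/3}\rfloor,\qquad m=\Bigl\lfloor\frac{n-1}{4Fs}\Bigr\rfloor,\qquad a=\Bigl\lceil\frac{4n}k\Bigr\rceil.$$
Take $J=J_{a,m,s,s}$ from Section 4, and let $X=X(k,J)$. Its slices have size $N=4Fsm$, where $n-O(n^{7/12})\le N\le n-1$. We claim that
$$R(X)\ge\Bigl(2+\frac1{16}-O(k^{-1/2})\Bigr)n.\tag{9}$$

We may assume $R(X)\le3n$. The subspace $W$ from Proposition 10 then has dimension at least $a-3n/k\ge n/k\ge8s^2$. Taking $F$ diagonal copies of every slice multiplies the Koszul rank by $F$. Hence (1) and Proposition 6 give
$$R(I_{\mathcal F}\otimes J|_W)\ge F(2s-1)\Bigl(2m-\frac{4a}{s^2}\Bigr)\ge N-\frac N{2s}-\frac{8Fa}s=n-O(n^{11/12}).$$
Substituting this into Proposition 10 proves (9).

The tensor $X$ has only $2k+a=O(n/k)$ slices. We fill the remaining ones as in [AFT]. Pad the slices of $X$ with zeros to size $n\times n$. Since $N\le n-1$, their last rows are zero. Adjoin $e=n-2k-a$ new slices, namely the matrix units in positions $(n,1),\dots,(n,e)$. The result is an explicit $n\times n\times n$ tensor $T_n$.

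Write the domain of $T_n$ as $U_1\oplus U_2$, corresponding to the old and the new slices. Take a minimal decomposition of $T_n$. Since $T_n$ is injective on $U_2$, some $e$ of the first factors restrict to a basis of $U_2^*$. Their common kernel is the graph of a linear map $U_1\to U_2$.

Restricting to this graph removes $e$ terms of the decomposition and changes the old slices only in the last row. Deleting that row recovers $X$, up to zero padding. Therefore
$$R(T_n)\ge e+R(X)\ge\Bigl(3+\frac1{16}-O(k^{-1/2})\Bigr)n.$$
This proves Theorem C. ∎
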